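\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand{\bba}{\mathbb{A}}
\newcommand{\bbc}{\mathbb{C}}
\newcommand{\bbp}{\mathbb{P}}
\newcommand{\bbr}{\mathbb{R}}
\newcommand{\bbz}{\mathbb{Z}}
\newcommand{\gm}{\mathbb{G}_m}
\newcommand{\frS}{\mathfrak{S}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\cala}{\mathcal{A}}
\newcommand{\cale}{\mathcal{E}}
\newcommand{\calo}{\mathcal{O}}
\newcommand{\calr}{\mathcal{R}}
\newcommand{\Ho}{\mathbf{H}}
\newcommand{\SH}{\mathbf{SH}}
\newcommand{\su}{\Sigma^\infty_+}
\newcommand{\rs}{\widetilde{\Sigma}^\infty}
\newcommand{\spec}{\operatorname{Spec}}
\newcommand{\fib}{\operatorname{fib}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\id}{\operatorname{id}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
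\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{properties}[theorem]{Properties}
\newtheorem{remark}[theorem]{Remark}

\title[Real forms of affine space]{Algebraic Cycles and Vector Bundles on Real Forms of Affine Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct smooth real varieties whose complexification is affine space, but which carry non-zero Chow classes of positive codimension and vector bundles that are not stably trivial. Thus the Quillen--Suslin theorem fails for real forms of polynomial rings. The complex points of these varieties are equivariantly contractible, so Bredon cohomology and Hodge theory do not distinguish them from a point. More generally, a compact real motivic spectrum occurs, up to suspension, as a summand in the reduced spectrum of a real form of affine space if and only if it vanishes over $\bbc$.
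\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Algebraic cycles on a real variety $X$ are usually studied through the complex variety $X_\bbc$ and the action of $\frS:=Gal(\bbc/\bbr)$ on the space $X(\bbc)$. The integral Deligne cohomology of dos Santos and Lima-Filho \cite{dSLF} is a refined invariant of this kind. It combines the Hodge filtration with bigraded Bredon cohomology, which improves on Borel cohomology in the same way that motivic cohomology improves on its \'etale version. One would like to know how much of the algebraic geometry of $X$ such data can recover.

In this paper we treat the extreme case in which $X_\bbc$ is as simple as possible. A \emph{real form of affine space} is a real variety $V$ with $V_\bbc\cong\bba^n_\bbc$. Such a form is isomorphic to $\bba^n_\bbr$ if $n\le 2$ \cite{Kam}, and there are partial results for $n=3$; cf. \cite{KR}. The general case belongs to the classical problems on affine space \cite{Kra}, and \cite{Sah} lists it as open for all $n\geq 3$. A weaker expectation is that every form at least shares the invariants of affine space: its Chow groups should vanish in positive codimension, and its vector bundles should be trivial, as in the theorem of Quillen and Suslin \cite{Qui}, \cite{Sus}. We show that this expectation fails, even when the equivariant topology is trivial.
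\smallskip

\noindent{\bf Theorem \ref{thm:serre}.}\ {\it For every $r\geq 1$ there are a real form $V$ of some affine space and an integer $c>0$ such that:
\begin{enumerate}[i.]
\item $CH^c(V)\cong(\bbz/2)^r$, and $CH^p(V)=0$ for $p\neq 0,c$;
\item $K_0(V)\cong\bbz\oplus(\bbz/2)^r$;
\item $V(\bbc)$ is $\frS$-equivariantly contractible.
\end{enumerate}}
\smallskip

In algebraic terms, there is an $\bbr$-algebra $A$ such that $A\otimes_\bbr\bbc$ is a polynomial ring, and such that some finitely generated projective $A$-module is not stably free. The reduced $K_0$ of any real form is killed by $2$, by the transfer, so the theorem realizes every non-zero finitely generated group that could occur. These forms are not retracts of affine spaces, and they remain pairwise distinct after multiplication by any $\bba^m$. In this respect they differ from the recent counterexample to cancellation \cite{OAI}, whose cylinder is an affine space. The theorem also gives a negative answer to the real analogue of the generalized Serre question on contractible complex varieties; see \cite{AO} for that question.

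Theorem \ref{thm:serre} comes from a general realization theorem. Let $\SH(k)$ be the stable motivic homotopy category of a field $k$, and let $\rs V$ be the reduced suspension spectrum of $V$. If $V$ becomes an affine space over an extension $L$, then $\rs V$ vanishes over $L$. Up to suspension and passage to summands, there is no other restriction.
\smallskip

\noindent{\bf Theorem \ref{thm:main}.}\ {\it Let $L/k$ be an extension of fields of characteristic zero, and let $E\in\SH(k)$ be compact. Then $E_L=0$ if and only if there are integers $a,b,n$ and a smooth affine $k$-variety $V$ with
$$
V_L\cong\bba^n_L\qquad\text{and}\qquad \rs V\cong\Sigma^{a,b}\big(E\oplus\Sigma^{-1}E\big).
$$}

For $\bbc/\bbr$ this stands in contrast with Smith theory, by which the real locus of a form is acyclic modulo $2$. The mod $2$ motivic cohomology of a form obeys no such rule.

The main difficulty is to pass from a homotopy over $L$ to an isomorphism of varieties. This is done with the following result, where $\cale(R)$ is a group of polynomial automorphisms of the ambient affine space; see Definition~\ref{def:E}.
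\smallskip

\noindent{\bf Theorem \ref{thm:orbits}.}\ {\it Let $D$ be given by $x_1y_1+x_2y_2+x_3y_3=P(z)$, where $P=0$ is a smooth hypersurface. For every smooth $k$-algebra $R$ one has a natural bijection $D(R)/\cale(R)\cong[\spec R,D]_{\bba^1}$.}
\smallskip

To prove Theorem \ref{thm:main}, we write a suspension of $E$ as the image of a projector $e$ on $\rs D$, for such a hypersurface $D$, and we represent $1-e$ by a morphism $f\colon D\to D$. The variety $V$ is a modification of affine space along the graph of $f$. Over $L$ the morphism $f$ is homotopic to the identity, so an ambient automorphism straightens its graph. The argument gives no explicit bound for $\dim V$, and it does not decide when $E$ itself can be realized without the second summand.

Several ingredients have well-known origins. Affine modifications, and the automorphisms of the hypersurfaces $xy=P(z)$, were studied by Kaliman and Zaidenberg \cite{KZ}. Asanuma \cite{Asa} used Rees algebras of embeddings to produce exotic structures on affine space. Our smooth models of Thom spaces are variants of those of Asok--Doran--Fasel \cite{ADF} and Asok--Dubouloz--{\O}stv{\ae}r \cite{ADO}. Theorem \ref{thm:orbits} is modelled on results of Fasel \cite{Fas} for unimodular rows and of Asok--Hoyois--Wendt \cite{AHW} for homogeneous spaces. Its proof adapts the patching methods of \cite{Qui}, \cite{BCW}, \cite{Lin} and \cite{Vor}. The passage from $E$ to $E\oplus\Sigma^{-1}E$ is a device familiar from \cite{Tho}.

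Section \ref{sec:back} collects the homotopy-theoretic background and introduces the hypersurfaces $D$. Modifications are discussed in Section \ref{sec:mod}, and the realization theorem is proved in Section \ref{sec:type}. In Section \ref{sec:cycles} we construct the spectrum which yields Theorem \ref{thm:serre}, and Section \ref{sec:del} returns to Deligne cohomology. The proof of Theorem \ref{thm:orbits} is independent of Sections \ref{sec:mod}--\ref{sec:del} and occupies Appendix \ref{app:proof}.

\section{Motivic spaces and hypersurfaces}
\label{sec:back}

Throughout, $k$ is a field of characteristic zero.

\subsection{The motivic homotopy categories}

We denote by $\Ho(k)$, $\Ho_\bullet(k)$ and $\SH(k)$ the unpointed, pointed and stable motivic homotopy categories of \cite{MV} and \cite{Voe}, and by $[-,-]_{\bba^1}$ the morphisms in $\Ho(k)$. For $X\in\Ho(k)$ put
$$
\rs X:=\fib(\su X\to\su\spec k).
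$$
When $X$ is pointed, this is its usual suspension spectrum. We write $\Sigma=\Sigma^{1,0}$, and we abbreviate the $\bbp^1$-suspension $\Sigma^{2j,j}E$ to $E\{j\}$. An \emph{affine bundle} is a Zariski locally trivial bundle whose fibers are affine spaces.

\begin{properties}
\label{facts}
The following results will be used.
\begin{enumerate}[i.]
\item (Purity \cite[\S3, Thm.~2.23]{MV}) If $Z\subset X$ is a closed pair of smooth varieties, then $X/(X\smallsetminus Z)$ is equivalent to the Thom space of the normal bundle. The equivalence is natural for transversal morphisms of pairs.
\item (Gluing) Let $W\to S$ be a smooth morphism of smooth varieties which is an affine bundle over a closed subvariety $Z\subset S$ and over $S\smallsetminus Z$. Then $W\to S$ is an $\bba^1$-equivalence. This is immediate from the cocartesian square of \cite[\S3, Thm.~2.21]{MV}.
\item (Stabilization \cite[Thm.~5.2]{Voe}) For pointed smooth varieties $C,D$,
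$$
\Hom(\rs C,\rs D)=\varinjlim_m\Hom_{\Ho_\bullet(k)}\big((\bbp^1)^{\wedge m}\wedge C,\ (\bbp^1)^{\wedge m}\wedge D\big).
$$
\item (Representability \cite[Prop.~2.1.3]{AHW}) Let $D$ be a smooth variety. Suppose that, for every \'etale map $B\to A$ of smooth $k$-algebras and every $h\in B$ with $B/hB\cong A/hA$, the functor $R\mapsto D(R[\Delta^\bullet])$ carries the square formed by $B,A,B_h,A_h$ to a homotopy cartesian square. Then $\pi_0D(R[\Delta^\bullet])=[\spec R,D]_{\bba^1}$ for all smooth $k$-algebras $R$.
\item (Conservativity \cite{Bac}) A compact object of $\SH(\bbc)$ whose integral motive vanishes is zero.
\end{enumerate}
\end{properties}

\subsection{Smooth models of Thom spaces}

By a \emph{complete intersection} of codimension $r$ we mean a subscheme $X\subset\bba^n$ with equations $g_1=\dots=g_r=0$ whose Jacobian matrix has rank $r$ at each point of $X$. Products and principal open subsets of complete intersections are complete intersections, and the topology of every smooth variety has a basis consisting of complete intersections.

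\begin{definition}
Let $P\in k[z_1,\dots,z_n]$ be a non-constant polynomial which, together with its partial derivatives, generates the unit ideal. Put
$$
\delta:=x_1y_1+x_2y_2+x_3y_3-P(z),\qquad q:=n+6.
$$
We call $D=\{\delta=0\}\subset\bba^q$ a \emph{suspension hypersurface}. It is an integral complete intersection of codimension one.
\end{definition}

Let $X$ be a complete intersection of codimension $r_0$. Given $r\geq r_0+3$, add $r-r_0$ new variables and set each of them equal to zero. This presents $X$ by equations $g_1,\dots,g_r$ in some $\bba^n$. Define
$$
D(X,r):=\Big\{\sum_{i=1}^r\lambda_ig_i=s(s-1)\Big\}\subset\bba^n\times\bba^r\times\bba^1,
$$
pointed at the origin.

\begin{lemma}
\label{lem:thom}
The variety $D(X,r)$ is a suspension hypersurface, and it is isomorphic to $(\bbp^1)^{\wedge r}\wedge X_+$ in $\Ho_\bullet(k)$. In particular, $(\bbp^1)^{\wedge m}\wedge D(X,r)\simeq D(X,r+m)$.
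\end{lemma}
\begin{proof}
The last three $g_i$ are variables that occur in no other equation. Hence $D=D(X,r)$ has the required shape, with $P=s(s-1)-\sum_{i\le r-3}\lambda_ig_i$. At a critical point of $P$ these $g_i$ vanish and $s=1/2$, so that $P=-1/4\ne0$.

Let $F\subset D$ be given by $g_1=\dots=g_r=0$ and $s=1$, and let $W=D\smallsetminus F$. The projection $D\to\bba^n$ is smooth, because $2s-1,g_1,\dots,g_r$ have no common zero on $D$. Over $X$ the variety $W$ is $X\times\bba^r$, and over $\{g_i\ne0\}$ one can solve for $\lambda_i$. By gluing, $W$ is $\bba^1$-contractible, and so $D\simeq D/W$. On the open set $s\neq0$ the ideal of $F\cong X\times\bba^r$ is generated by $g_1,\dots,g_r$. Thus $F$ has trivial normal bundle of rank $r$, and purity gives the result.
\end{proof}

\subsection{Homotopy classes and automorphisms}

Fix a suspension hypersurface $D=\{\delta=0\}\subset\bba^q$. For a $k$-algebra $R$, let $\cala(R)$ be the group of $R$-automorphisms of $\bba^q_R$ that preserve the function $\delta$. It acts on $D(R)$.

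\begin{definition}
\label{def:E}
Let $\cale(R)\subset\cala(R)$ consist of the specializations $G(w)$, where $l\geq0$, $w\in R^l$, and $G\in\cala(k[w_1,\dots,w_l])$ satisfies $G(0)=\id$.
\end{definition}

This is a subgroup, as one sees by using disjoint sets of parameters for the factors of a product. It is functorial in $R$, and $\cale(R)\to\cale(R/I)$ is surjective for every ideal $I$.

\begin{theorem}
\label{thm:orbits}
For every smooth $k$-algebra $R$, the natural map from $D(R)$ to $[\spec R,D]_{\bba^1}$ induces a bijection
$$
D(R)/\cale(R)\ \cong\ [\spec R,D]_{\bba^1}.
$$
\end{theorem}
\begin{proof}
The proof is given in Appendix \ref{app:proof}.
\end{proof}

\section{Affine modifications along graphs}
\label{sec:mod}

Let $C=\{\gamma(a)=0\}\subset\bba^p$ and $D=\{\delta(\xi)=0\}\subset\bba^q$ be suspension hypersurfaces, and let $f\colon C\to D$ be a morphism. Its graph
$$
\Gamma=\{(f(a),a)\mid a\in C\}
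$$
lies in the divisor $D\times\bba^p$ of $\bba^q\times\bba^p$. Let $I\subset k[\xi,a]$ be the ideal of $\Gamma$.

\begin{definition}
The \emph{modification along $f$} is $V(f):=\spec k[\xi,a][I/\delta]$, where the ring is formed inside $k[\xi,a][1/\delta]$.
\end{definition}

This construction commutes with extension of the ground field.

\begin{proposition}
\label{prop:mod}
Let $\pi\colon V(f)\to\bba^{q+p}$ be the natural morphism.
\begin{enumerate}[i.]
\item The variety $V(f)$ is a complete intersection.
\item The morphism $\pi$ is an isomorphism over $U=\{\delta\neq0\}$, and the scheme $V_0=\pi^{-1}(D\times\bba^p)$ is an affine bundle over $\Gamma$.
\item One has $\rs V(f)\cong\fib(\rs f)\{1\}$.
\end{enumerate}
\end{proposition}
\begin{proof}
Extend $f$ to a polynomial map $(F_1,\dots,F_q)\colon\bba^p\to\bba^q$. The ideal $I$ is generated by $u_0=\gamma(a)$ and the $u_i=\xi_i-F_i(a)$, and their differentials are independent along $\Gamma$. Write $\delta=\sum_{i=0}^qb_iu_i$. With new variables $t,w_0,\dots,w_q$, consider the scheme $V'$ defined by
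\begin{equation}
\label{eq:V}
tw_i=u_i\quad(0\le i\le q),\qquad\sum_{i=0}^q b_iw_i=1.
\end{equation}
The first $q+1$ equations have independent differentials along $V'$. Where $t\neq0$ this is seen from the variables $w_i$, and where $t=0$ it is seen from the $du_i$, since the point then lies over $\Gamma$. The vector field $\sum w_i\partial_{w_i}-t\partial_t$ annihilates each $tw_i-u_i$ and sends $\sum b_iw_i$ to itself. Hence all $q+2$ differentials are independent, and $V'$ is a complete intersection of dimension $p+q$.

On $V'$ one has $t=\delta$, and the open set $t\ne0$ is isomorphic to $U$. The subscheme $t=0$ is defined in $\Gamma\times\bba^{q+1}$ by $\sum b_iw_i=1$. The $b_i$ have no common zero on $\Gamma$, because there $\sum b_i\,du_i=d\delta\neq0$. So this subscheme is an affine bundle over $\Gamma$, and its dimension is $p+q-1$. Consequently $U$ is dense in the smooth scheme $V'$, and $\calo(V')$ is the subring of $\calo(U)$ generated by $k[\xi,a]$ and the $u_i/\delta$. Thus $V'=V(f)$, which proves (i) and (ii).

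By (ii), $\pi$ is transversal to $D\times\bba^p$, and $\delta$ trivializes both normal bundles. Purity gives a morphism of cofiber sequences
$$
\begin{array}{ccccc}
\su U&\longrightarrow&\su V(f)&\longrightarrow&(\su V_0)\{1\}\\
\|&&\downarrow&&\downarrow\\
\su U&\longrightarrow&\su\bba^{q+p}&\longrightarrow&\big(\su(D\times\bba^p)\big)\{1\}.
\end{array}
$$
The middle and right vertical maps therefore have the same fiber. The middle one has fiber $\rs V(f)$. Since $V_0\simeq\Gamma\cong C$, the right one is identified with $(\su f)\{1\}$. Finally, $\fib(\su f)\cong\fib(\rs f)$.
\end{proof}

\begin{proposition}
\label{prop:trivial}
If $f\colon D\to D$ represents the identity in $\Ho(k)$, then $V(f)\cong\bba^{2q}$.
\end{proposition}
\begin{proof}
Regard $f$ and $\id$ as elements of $D(R)$, where $R=k[a]/(\delta(a))$. By Theorem \ref{thm:orbits} one has $f=g\cdot\id$ for some $g\in\cale(R)$. Lift $g$ to $\tilde g\in\cale(k[a])$. The two automorphisms
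$$
(\xi,a)\longmapsto(\xi,a+\xi)\qquad\text{and}\qquad(\xi,a)\longmapsto(\tilde g(a)\xi,a)
$$
of $\bba^{2q}$ preserve $\delta(\xi)$. The first carries $D\times\{0\}$ to the diagonal of $D\times D$, and the second carries this diagonal to $\Gamma$. The ideal of $D\times\{0\}$ is $(\delta,a_1,\dots,a_q)$. Hence $\calo(V(f))$ is isomorphic to
$$
k[\xi,a][a_1/\delta,\dots,a_q/\delta]=k[\xi_1,\dots,\xi_q,a_1/\delta,\dots,a_q/\delta],
$$
which is a polynomial ring.
\end{proof}

\section{The homotopy type of a form}
\label{sec:type}

\subsection{Realization of compact spectra}

\begin{definition}
Let $\calr$ be the class of objects $E\in\SH(k)$ such that $E\{j\}$ is a direct summand of $\su X$, for some $j\in\bbz$ and some complete intersection~$X$.
\end{definition}

If $E\in\calr$, then Lemma \ref{lem:thom} shows that, for all large $j$, the spectrum $E\{j\}$ is a summand of $\rs D$ with $D=D(X,r)$. Below, \emph{increasing $j$} by $m$ means replacing $D$ by $D(X,r+m)$ and transporting all maps along the equivalence of that lemma.

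\begin{lemma}
\label{lem:R}
The class $\calr$ is closed under taking fibers of morphisms. For every compact $E\in\SH(k)$ there is an $n\geq0$ with $\Sigma^{-n}E\in\calr$.
\end{lemma}
\begin{proof}
Let $\varphi\colon E\to E'$ be a morphism between objects of $\calr$. Choose $j$ and hypersurfaces as above, with
$$
\rs D=E\{j\}\oplus F\qquad\text{and}\qquad\rs D'=E'\{j\}\oplus F'.
$$
By stabilization, after increasing $j$ the map $\varphi\{j\}\oplus0$ comes from a map $D\to D'$ in $\Ho_\bullet(k)$. By Theorem \ref{thm:orbits}, the underlying unpointed map is represented by a morphism of varieties $f$. Proposition \ref{prop:mod} shows that $\fib(\varphi)\{j+1\}$ is a summand of $\rs V(f)$. The latter is a summand of $\su V(f)$, since $V(f)$ has rational points. As $V(f)$ is a complete intersection, $\fib(\varphi)\in\calr$.

In particular, $\calr$ is closed under $\Sigma^{-1}$, and by definition it is closed under summands. Hence the objects $E$ with $\Sigma^{-n}E\in\calr$ for large $n$ form a thick subcategory. It contains $\Sigma^{a,b}\su X$ for all $a,b$ and all complete intersections $X$. These compact objects generate $\SH(k)$, because a spectrum that receives no non-zero map from them has vanishing homotopy sheaves. By \cite[Lemma 2.2]{Nee}, a thick subcategory containing a set of compact generators contains all compact objects.
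\end{proof}

\begin{theorem}
\label{thm:main}
Let $L/k$ be a field extension and let $E\in\SH(k)$ be compact. Then $E_L=0$ if and only if there are integers $a,b,n$ and a smooth affine $k$-variety $V$ with
$$
V_L\cong\bba^n_L\qquad\text{and}\qquad \rs V\cong\Sigma^{a,b}\big(E\oplus\Sigma^{-1}E\big).
$$
If moreover $E\in\calr$, one can take $a=2b$.
\end{theorem}
\begin{proof}
If such a $V$ exists, then $(\rs V)_L=0$ and hence $E_L=0$.

Conversely, suppose that $E_L=0$. By Lemma \ref{lem:R} we may assume that $E\in\calr$. Choose $D=D(X,r)$ and a projector $e$ on $\rs D$ with image $E\{j\}$. Then $e_L=0$.

By stabilization over $k$, after increasing $j$ the map $1-e$ comes from an endomorphism $\psi$ of $D$ in $\Ho_\bullet(k)$. The maps $\psi_L$ and $\id$ agree in $\SH(L)$. By stabilization over $L$, after increasing $j$ once more they agree in $\Ho_\bullet(L)$. Use Theorem \ref{thm:orbits} to represent $\psi$, as a map in $\Ho(k)$, by a $k$-morphism $f\colon D\to D$, and put $V=V(f)$.

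Since $f_L$ represents the identity in $\Ho(L)$, Proposition \ref{prop:trivial}, applied over $L$, gives $V_L=V(f_L)\cong\bba^{2q}_L$. On the other hand, $1-e$ is zero on $E\{j\}$ and is the identity on the complementary summand. By Proposition \ref{prop:mod},
$$
\rs V\cong\fib(1-e)\{1\}\cong\big(E\oplus\Sigma^{-1}E\big)\{j+1\}.
$$
This proves both assertions.
\end{proof}

\subsection{The real locus}

Now let $k=\bbr$ and $L=\bbc$. Taking real points defines realization functors on the motivic homotopy categories; cf. \cite[\S3.3]{MV}. They are compatible with smash products and send $\bbp^1$ to $S^1$.

\begin{proposition}
\label{prop:real}
Suppose that $E_\bbc=0$ and that the real realization of $E$ vanishes. Let $V$ be the form constructed above. Then $V(\bbr)$ is contractible, and $V(\bbc)$ is $\frS$-equivariantly contractible.
\end{proposition}
\begin{proof}
The manifold $D(\bbr)\simeq S^r\wedge X(\bbr)_+$ is simply connected, as $r\geq3$. The real realization of $e$ is zero, so $f$ induces the identity on the homology of $D(\bbr)$. Therefore $f\colon D(\bbr)\to D(\bbr)$ is a homotopy equivalence.

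Zero is a regular value of $\delta$ on both $V(\bbr)$ and $\bbr^{2q}$. It divides each of them into two manifolds with boundary, $\{\delta\geq0\}$ and $\{\delta\le0\}$. On each piece $\pi$ is a homotopy equivalence, being a homeomorphism on the interior. On the common boundary $\pi$ is the map
$$
V_0(\bbr)\longrightarrow D(\bbr)\times\bbr^q,
$$
which is identified up to homotopy with $f$. By the gluing lemma for homotopy equivalences, $V(\bbr)\to\bbr^{2q}$ is a homotopy equivalence.

Thus the smooth $\frS$-manifold $V(\bbc)$ and its fixed point set are both contractible. The equivariant Whitehead theorem gives the last assertion.
\end{proof}

\section{The groups $CH^*(V)$ and $K_0(V)$}
\label{sec:cycles}

\subsection{A spectrum that vanishes over $\bbc$}

The simplest non-zero compact real spectrum killed by complexification is the cone of $2\langle1\rangle-\langle-1\rangle\in GW(\bbr)$. Its motive vanishes, as observed in \cite{Bon}, so it produces no cycles. We use instead an analogue of the Koszul objects that occur among real Artin--Tate motives \cite{BG}. It arises from comparing a join of two affine circles with an affine $3$-sphere. Relations of this type among quadrics go back to Hu \cite{Hu}.

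For a pair of real coordinates $z=(z',z'')$, write $|z|^2=z'^2+z''^2$, and multiply such pairs as complex numbers. Consider the real algebraic groups
$$
T=\{|a|^2=1\}\qquad\text{and}\qquad Q=\{|z|^2+|w|^2=1\},
$$
where $Q$ is the group of quaternions $z+wj$ of norm one. The function field $K$ of the conic $x^2+y^2=-1$ splits the quaternions, so $Q_K\cong SL_{2,K}$. As $SL_2(K)$ is generated by elementary matrices, any two points of $Q(K)$ are joined by a morphism from $\bba^1_K$.

After spreading out, we obtain a non-empty principal open subset $Y$ of this affine conic, an isomorphism $Y\times Q\cong Y\times SL_2$ over $Y$, and a morphism
$$
(\zeta,\omega)\colon Y\times\bba^1\to Q
$$
which is equal to $(0,1)$ at $s=0$ and to $(1,0)$ at $s=1$. The curve $Y$ is a geometrically connected complete intersection with $Y(\bbr)=\emptyset$. Moreover $Pic(Y)=0$, because the Picard group of the projective conic is generated by its closed point at infinity.

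Let $J$ be the join of $T$ with itself. It is obtained from $T\times T\times\bba^1$ by collapsing the first factor at $s=0$ and the second factor at $s=1$, and one has $J\simeq S^1\wedge T\wedge T$. The formula
$$
(y,a,b,s)\longmapsto\big(y,\ a\,\zeta(y,s),\ b\,\omega(y,s)\big)
$$
defines a map $Y\times J\to Y\times Q\cong Y\times SL_2$ over $Y$. Recall that $SL_2\simeq S^1\wedge\gm\wedge\gm$. Passing to spectra, taking fibers over $\su Y$ and desuspending once, we obtain a map
\begin{equation}
\label{eq:u}
u\colon\ A:=\su Y\wedge(\rs T)^{\wedge2}\ \longrightarrow\ B:=\su Y\wedge(\rs\gm)^{\wedge2}.
\end{equation}

\begin{lemma}
\label{lem:E}
The spectrum $E:=\fib(u)$ belongs to $\calr$, its real realization vanishes, and $E_\bbc=0$.
\end{lemma}
\begin{proof}
The spectra $A$ and $B$ are summands of $\su(Y\times T^2)$ and $\su(Y\times\gm^2)$. Hence $E\in\calr$ by Lemma \ref{lem:R}. The real realizations of $A$ and $B$ vanish, because $Y(\bbr)=\emptyset$.

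Over $\bbc$ one has $T\cong\gm$, so both sides of \eqref{eq:u} have motive $M(Y_\bbc)(2)[2]$. Since $u$ is induced by a map over $Y$, it acts on this motive as multiplication by an element $d\in H^{0,0}(Y_\bbc,\bbz)=\bbz$. Up to sign, $d$ is the topological degree of the map on the fibers over any point $y\in Y(\bbc)$.

Put $z_1=z'+iz''$ and $w_1=w'+iw''$. Then $(z_1,w_1)\colon Q_\bbc\to\bba^2\smallsetminus0$ is an affine bundle, and we must compute the degree of the map
$$
S^1*S^1\longrightarrow\bbc^2\smallsetminus0,\qquad(a,b,s)\longmapsto\big(a\,\zeta_1(y,s),\ b\,\omega_1(y,s)\big),
$$
where $0\le s\le1$. The space $\bbc^2\smallsetminus0$ is simply connected. Hence the path $(\zeta_1,\omega_1)$ is homotopic, with fixed end points, to the path $(s,1-s)$. The latter gives the standard equivalence $S^1*S^1\simeq\bbc^2\smallsetminus0$. Thus $d=\pm1$, and the motive of $E_\bbc$ is zero. By conservativity, $E_\bbc=0$.
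\end{proof}

\subsection{An application}

For a smooth real variety $Z$, let $N$ denote push-forward along $Z_\bbc\to Z$, and put
$$
\overline{CH}{}^p(Z):=CH^p(Z)/N\,CH^p(Z_\bbc),\qquad\overline{K}_0(Z):=K_0(Z)/N\,K_0(Z_\bbc).
$$

\begin{proposition}
\label{prop:groups}
Let $W$ be a non-empty real complete intersection. There are a real form $V$ of affine space and an integer $c>0$ such that $V(\bbc)$ is equivariantly contractible and
$$
CH^p(V)\cong\overline{CH}{}^{p-c}(W\times Y)\quad(p>0),\qquad K_0(V)\cong\bbz\oplus\overline{K}_0(W\times Y).
$$
\end{proposition}
\begin{proof}
Write $A_W,B_W,E_W$ for the smash products of $A,B,E$ with $\su W$. The three conclusions of Lemma \ref{lem:E} hold for $E_W$ as well. Theorem \ref{thm:main} and Proposition \ref{prop:real} provide a form $V$, with $V(\bbc)$ equivariantly contractible, such that
\begin{equation}
\label{eq:VW}
\rs V\cong\big(E_W\oplus\Sigma^{-1}E_W\big)\{b\}.
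\end{equation}

Let $H^{*,*}$ be either motivic cohomology or algebraic $K$-theory, regarded as a cohomology theory on $\SH(\bbr)$; cf. \cite[\S6]{Voe}. For a smooth variety $Z$, the group $H^{2p,p}(Z)$ is $CH^p(Z)$ or $K_0(Z)$, respectively, and $H^{i,p}(Z)=0$ for $i>2p$. Hence, for $i\geq2p$,
$$
H^{i,p}(B_W)=H^{i-2,p-2}(W\times Y)=0.
$$
The long exact sequence of $E_W\to A_W\to B_W$ now gives
\begin{gather*}
H^{2p,p}(E_W)\cong H^{2p,p}(A_W),\\
H^{2p,p}(\Sigma^{-1}E_W)=H^{2p+1,p}(E_W)\cong H^{2p+1,p}(A_W)=0.
\end{gather*}

To compute $H^{2p,p}(A_W)$, note that $T$ is the complement in $\bbp^1$ of a closed point $\spec\bbc$. Let $Z$ be smooth. By localization, $H^{2p,p}(Z\times T)$ is the cokernel of the push-forward
$$
H^{2p-2,p-1}(Z_\bbc)\longrightarrow H^{2p,p}(Z\times\bbp^1).
$$
The image lies in the kernel of restriction to the base point of $T$. By the projective bundle formula, push-forward to $Z$ identifies that kernel with $H^{2p-2,p-1}(Z)$. We obtain an isomorphism, natural in $Z$,
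\begin{equation}
\label{eq:circle}
H^{2p,p}(\su Z\wedge\rs T)\cong H^{2p-2,p-1}(Z)/N\,H^{2p-2,p-1}(Z_\bbc).
\end{equation}

Apply \eqref{eq:circle} to $Z\times T$, and pass to the summand that vanishes at the base point of this factor $T$. Every class in $H^{2*,*}(Z_\bbc\times\gm)$ is pulled back from $Z_\bbc$, so the norms have no component in that summand. A second application of \eqref{eq:circle}, with $Z=W\times Y$, then shows that $H^{2p,p}(A_W)$ is $\overline{CH}{}^{p-2}(W\times Y)$ or $\overline{K}_0(W\times Y)$, respectively.

Since $V$ has a real point, its cohomology is the sum of that of $\spec\bbr$ and that of $\rs V$. The formulae follow from \eqref{eq:VW}, with $c=b+2$. Finally, $\overline{CH}{}^0(W\times Y)\neq0$ if $W$ is a point, and $b$ may be increased at will in the proof of Theorem \ref{thm:main}; in every case we can therefore take $c>0$.
\end{proof}

\begin{theorem}
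\label{thm:serre}
For every $r\geq 1$ there are a real form $V$ of some affine space and an integer $c>0$ such that:
\begin{enumerate}[i.]
\item $CH^c(V)\cong(\bbz/2)^r$, and $CH^p(V)=0$ for $p\neq 0,c$;
\item $K_0(V)\cong\bbz\oplus(\bbz/2)^r$;
\item $V(\bbc)$ is $\frS$-equivariantly contractible.
\end{enumerate}
\end{theorem}
\begin{proof}
Since $Pic(Y)=0$, one has $CH^*(Y)=\bbz$ and $K_0(Y)=\bbz$. Since $Y_\bbc$ is connected, the image of $N$ is $2\bbz$ in both cases. Apply Proposition \ref{prop:groups} to a set $W\subset\bba^1$ of $r$ real points.
\end{proof}

\begin{corollary}
There is a real form $V$ of affine space with an algebraic vector bundle that is not stably trivial, although its complexification is algebraically trivial and its associated Real vector bundle on $V(\bbc)$ is topologically trivial.
\end{corollary}
\begin{proof}
By (ii), some vector bundle on $V$ is not stably trivial. Its complexification is trivial by the Quillen--Suslin theorem, and the associated Real bundle is trivial by (iii).
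\end{proof}

\section{A remark on Deligne cohomology}
\label{sec:del}

For smooth proper $X$, the groups $H^i_{\mathcal{D}/\bbr}(X;\bbz(p))$ of \cite{dSLF} lie in a long exact sequence whose other terms are
$$
H^{i,p}_{\text{Br}}(X(\bbc),\underline{\bbz})\oplus\big\{F^pH^i(X(\bbc);\bbc)\big\}^\frS\qquad\text{and}\qquad H^i(X(\bbc);\bbc)^\frS.
$$
Consider any extension of the theory to smooth quasi-projective varieties that retains this natural sequence, with $F$ the Hodge filtration of the mixed Hodge structure.

Let $V$ be as in Theorem \ref{thm:serre}. The map $V\to\spec\bbr$ induces isomorphisms on all the displayed groups. By the five lemma it induces an isomorphism on Deligne cohomology, whose inverse is restriction to a real point. A class in $CH^c(V)$ restricts to zero at that point. Therefore every cycle map to Deligne cohomology that commutes with pull-backs vanishes on $CH^c(V)$.

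In other words, the variety $X_\bbc$, the equivariant homotopy type of $X(\bbc)$ and the integral real Deligne cohomology of $X$, taken together, do not even bound the size of the Chow groups of a smooth affine real variety $X$.

\appendix
\section{Proof of Theorem \ref{thm:orbits}}
\label{app:proof}

For $\sigma,\sigma'\in D(R)$, write $\sigma\sim\sigma'$ if they lie in the same $\cale(R)$-orbit. Let $o\in D(k)$ be the point $x=(0,0,1)$, $y=(0,0,P(0))$, $z=0$.

\subsection{Elementary automorphisms and patching}

Consider the polynomial
$$
\Pi(z,v,c):=\big(P(z+vc)-P(z)\big)/v,
$$
where $v$ is a scalar and $c$ is a vector of length $n$. It satisfies $\Pi(z,0,c)=\nabla P(z)\cdot c$. For $i\neq j$, $a\in R$ and $c\in R^n$, the following automorphisms preserve $\delta$ and belong to $\cale(R)$. Coordinates that are not listed remain fixed.
\begin{align*}
\alpha_i(c)&\colon\quad z\mapsto z+x_ic,&&y_i\mapsto y_i+\Pi(z,x_i,c);\\
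\beta_i(c)&\colon\quad z\mapsto z+y_ic,&&x_i\mapsto x_i+\Pi(z,y_i,c);\\
\varepsilon_{ij}(a)&\colon\quad x_i\mapsto x_i+ax_j,&&y_j\mapsto y_j-ay_i;\\
\theta_{ij}(a)&\colon\quad y_i\mapsto y_i+ax_j,&&y_j\mapsto y_j-ax_i.
\end{align*}

\begin{lemma}[The semilocal argument]
\label{lem:semi}
Let $\sigma=(x,y,z)\in D(R)$. If only finitely many maximal ideals of $R$ contain $x_1$, then $\sigma\sim o$. In particular, $\cale(R)$ acts transitively on $D(R)$ when $R$ is local.
\end{lemma}
\begin{proof}
The automorphism $\beta_2(c)\varepsilon_{23}(a)$ fixes $x_1$ and replaces $x_2$ by
\begin{equation}
\label{eq:generic}
x_2+ax_3+\Pi(z,y_2,c).
\end{equation}
Over the residue field of any prime containing $x_1$, this is a non-constant polynomial in $(a,c)$. If $y_2\ne0$ there, the reason is that $P$ is non-constant. If $y_2=0$ and the polynomial were constant, then $x_3=0$ and $\nabla P(z)=0$. The equation of $D$ would then give $P(z)=0$, contrary to the hypothesis on $P$.

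As $k$ is infinite, we can choose $(a,c)\in k^{n+1}$ so that \eqref{eq:generic} lies in none of the maximal ideals containing $x_1$. Thus we may assume that $(x_1,x_2)=R$. Now use $\varepsilon_{31}$ and $\varepsilon_{32}$ to arrange $x_3=1$, and then $\varepsilon_{13}$ and $\varepsilon_{23}$ to arrange $x_1=x_2=0$. Use $\alpha_3$ to arrange $z=0$, and finally $\theta_{13}$ and $\theta_{23}$ to arrange $y_1=y_2=0$. The equation of $D$ forces $y_3=P(0)$.
\end{proof}

\begin{lemma}[The dilation argument]
\label{lem:dil}
Let $G$ be as in Definition \ref{def:E} and let $e\geq0$. There is an $N$ such that, for every $k$-algebra $R$, every $h\in R$ and all $v,v'\in R^l$, the automorphism
$$
G(h^{-e}v+h^Nv')\,G(h^{-e}v)^{-1}\in\cale(R_h)
$$
comes from $\cale(R)$.
\end{lemma}
\begin{proof}
Treat $h,v,v'$ as indeterminates. The polynomial automorphism $G(w+w')G(w)^{-1}$ and its inverse are congruent to the identity modulo the ideal $(w')$. Take $N$ larger than $e$ times their degrees in $w$. The substitution $w=h^{-e}v$, $w'=h^Nv'$ then leaves no denominators in either map. The result is an element of $\cala(k[h,v,v'])$ which is the identity at $v'=0$, and we specialize it.
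\end{proof}

\begin{corollary}
\label{cor:patch}
Let $B$ be a $k$-algebra.
\begin{enumerate}[i.]
\item Suppose that $B$ is a domain and that $\sigma\in D(B[t])$. If $\sigma\sim\sigma(0)$ over $B_\fm[t]$ for every maximal ideal $\fm$ of $B$, then $\sigma\sim\sigma(0)$ over $B[t]$.
\item Let $A$ be a $B$-algebra and let $h\in B$ be such that $B\to A/hA$ is surjective. Then every element of $\cale(A_h)$ is a product $gg'$, with $g$ coming from $\cale(A)$ and $g'$ coming from $\cale(B_h)$.
\end{enumerate}
\end{corollary}
\begin{proof}
(i) Following Quillen, let $\mathfrak{a}$ be the set of those $a\in B$ for which $\sigma(t+as)\sim\sigma(t)$ over $B[t,s]$. The substitutions $s\mapsto bs$ and $t\mapsto t+a's$ show that $\mathfrak{a}$ is an ideal. Given $\fm$, we can write $\sigma(t)=G(v(t)/h)\,\sigma(0)$, with $h\notin\fm$ and $v\in B[t]^l$. Take $N$ from Lemma \ref{lem:dil}, with $e=1$, and write
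$$
v(t+h^{N+1}s)=v(t)+h^{N+1}v',\qquad v'\in B[t,s]^l.
$$
The lemma provides an element of $\cale(B[t,s])$ which carries $\sigma(t)$ to $\sigma(t+h^{N+1}s)$ over $B_h[t,s]$. Since $B$ is a domain, it does so over $B[t,s]$. Hence $h^{N+1}\in\mathfrak{a}$. It follows that $1\in\mathfrak{a}$, and we set $t=0$.

(ii) Write the given element as $G(h^{-e}a)$ with $a\in A^l$, and take $N$ from Lemma \ref{lem:dil}. Since $B\to A/h^{e+N}A$ is surjective, we have $a=v+h^{e+N}v'$ with $v\in B^l$ and $v'\in A^l$. Put $g'=G(h^{-e}v)$ and apply the lemma.
\end{proof}

\subsection{Homotopy invariance of orbits}

We use the following result of Lindel \cite{Lin}. Let $B$ be a regular local ring of positive dimension, essentially of finite type over the perfect field $k$. Then $B$ has a subring $B'$, which is the localization at a prime of a polynomial ring over a field $K\supset k$, and there is a non-zero $h\in B'$ in the maximal ideal of $B$ such that $B'/hB'\cong B/hB$. The equality $hB\cap B'=hB'$ implies that $B\cap B'_h=B'$ inside $B_h$.

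\begin{proposition}
\label{prop:HI}
Let $B$ be a regular domain essentially of finite type over $k$. Then $\sigma\sim\sigma(0)$ for every $\sigma\in D(B[t])$.
\end{proposition}
\begin{proof}
\noindent{\bf Step 1:}\ \emph{If $K\supset k$ is a field, then $\sigma\sim o$ for every $\sigma\in D(K[t_1,\dots,t_d])$.}

We use induction on $d$. The case $d=0$ is contained in Lemma \ref{lem:semi}. For $d>0$ we may assume that $x_1\neq0$. Indeed, if $x_1=0$, then \eqref{eq:generic}, taken at the zero ideal, allows us to arrange $x_2\ne0$, and we then apply $\varepsilon_{12}(1)$. After a linear change of the variables $t_i$, the polynomial $x_1$ is a non-zero constant times a monic polynomial in $t_d$ over $C=K[t_1,\dots,t_{d-1}]$.

For each maximal ideal $\fm$ of $C$, the ring $C_\fm[t_d]/(x_1)$ is finite over $C_\fm$, so it has finitely many maximal ideals. Lemma \ref{lem:semi} gives $\sigma\sim o\sim\sigma|_{t_d=0}$ over $C_\fm[t_d]$. By Corollary \ref{cor:patch}(i), $\sigma\sim\sigma|_{t_d=0}$ over $C[t_d]$, and the induction hypothesis applies.
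\smallskip

\noindent{\bf Step 2:}\ \emph{If $B=K[t_1,\dots,t_d]_{\mathfrak{p}}$, then $\sigma\sim o$ for every $\sigma\in D(B[t])$.}

Here we use a substitution due to Roitman \cite{Roi}. By Lemma \ref{lem:semi} we may assume that $\sigma(0)=o$. Let $u\notin\mathfrak{p}$ be a common denominator for the coefficients of $\sigma$. Then $\sigma(ut)$ is defined over $K[t_1,\dots,t_d,t]$, so $\sigma(ut)\sim o$ by Step 1. Now substitute $t/u$ for $t$.
\smallskip

\noindent{\bf Step 3:}\ \emph{The general case.}

We use induction on $\dim B$. Dimension zero is covered by Step 1. By Corollary \ref{cor:patch}(i) we may assume that $B$ is local of positive dimension, so that $\sigma(0)\sim o$. Choose $B'$ and $h$ as in Lindel's result. Since $\dim B_h<\dim B$, we have $\sigma\sim o$ over $B_h[t]$. Corollary \ref{cor:patch}(ii) gives
$$
\sigma=gg'o,\qquad g\in\cale(B[t]),\quad g'\in\cale(B'_h[t]).
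$$
The point $g^{-1}\sigma=g'o$ has coordinates in $B[t]\cap B'_h[t]=B'[t]$. It is equivalent to $o$ by Step 2. Hence $\sigma\sim o\sim\sigma(0)$ over $B[t]$.
\end{proof}

\subsection{The proof}

It remains to verify the hypothesis of Properties \ref{facts}(iv). Recall that the quotient map for a free action of a simplicial group is a Kan fibration, and that coset spaces of simplicial groups are Kan complexes.

\begin{lemma}
\label{lem:simp}
Let $G_1\to G\leftarrow G_2$ be simplicial groups acting compatibly on simplicial sets $X_1\to X\leftarrow X_2$. Suppose that $X/G$ and $X_2/G_2$ are constant, and that the map $G_1\times G_2\to G$ given by $(g_1,g_2)\mapsto g_1g_2^{-1}$ is surjective. Then $F:=X_1\times_XX_2$ is the homotopy fiber product.
\end{lemma}
\begin{proof}
Both $X$ and $X_2$ are disjoint unions of orbits of vertices, so they are Kan complexes. The map $G\times X\to X\times X$ sending $(g,x)$ to $(gx,x)$ is a Kan fibration. Indeed, on an orbit $G/K$ it becomes a product with fiber $K$ after pull-back along the surjection $G\times G\to G/K\times G/K$.

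Let $PG$ be the contractible simplicial group of paths in $G$ starting at $1$, and let $e\colon PG\to G$ be the end-point fibration. The map $(\gamma,x_2)\mapsto e(\gamma)x_2$ is a composition of fibrations
$$
PG\times X_2\longrightarrow G\times X_2\longrightarrow X\times X_2\longrightarrow X.
$$
Hence the homotopy fiber product is
$$
Z=\{(x_1,\gamma,x_2)\in X_1\times PG\times X_2\mid x_1=e(\gamma)x_2\text{ in }X\},
$$
and $F$ is the fiber of $Z\to PG$ over the constant path.

The contractible group $H=PG_1\times PG_2$ acts on $Z$ by
$$
(\gamma_1,\gamma_2)\cdot(x_1,\gamma,x_2)=\big(e(\gamma_1)x_1,\ \gamma_1\gamma\gamma_2^{-1},\ e(\gamma_2)x_2\big),
$$
compatibly with its action on $PG$. The surjection $G_1\times G_2\to G$ is a projection onto a coset space, hence a fibration. Therefore $H\to PG$ is a trivial fibration. So $H$ acts transitively on $PG$ in each degree, and the stabilizer $H_0$ of the constant path is contractible. It follows that $Z=(H\times F)/H_0$, with $H_0$ acting freely. Both maps $F\to H\times F\to Z$ are thus weak equivalences.
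\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:orbits}]
For a smooth $k$-algebra $R$, put
$$
X(R)=D(R[\Delta^\bullet])\qquad\text{and}\qquad G(R)=\cale(R[\Delta^\bullet]).
$$
The ring $R$ is a finite product of regular domains, and the relation $\sim$ can be checked on each factor: one takes the parameters $w$ to be zero on the other factors. Proposition \ref{prop:HI}, applied to one variable at a time, shows that $X(R)/G(R)$ is the constant simplicial set $D(R)/\cale(R)$. Each element $G(w)$ of $\cale(R)$ is joined to the identity by the path $G(tw)$. Consequently
$$
\pi_0X(R)=D(R)/\cale(R).
$$

Now let $B\to A$ and $h$ be as in Properties \ref{facts}(iv). Since $D$ is a Nisnevich sheaf,
$$
X(B)=X(A)\times_{X(A_h)}X(B_h).
$$
By Corollary \ref{cor:patch}(ii), the map $G(A)\times G(B_h)\to G(A_h)$ is surjective in every simplicial degree. Lemma \ref{lem:simp} shows that the square is homotopy cartesian. Therefore $\pi_0X(R)=[\spec R,D]_{\bba^1}$, as required.
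\end{proof}

\end{document}
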